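# The Wiles defect at Steinberg primes for $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Böckle, Khare and Manning computed the Wiles defect of Hecke algebras for $\mathrm{GL}_2$ with Steinberg conditions at primes $q\equiv1\pmod p$. We compute it for $\mathrm{GL}_n$, for every $n<p$. We also prove an integral $R=\mathbf T$ theorem and a Ribet–Takahashi formula in rank $n$. The main step shows that the Steinberg deformation ring is Cohen–Macaulay and determines its equations and dualizing module. Its special fibre is the variety of pairs of commuting nilpotent matrices.

## 1. Introduction

Let $E/\mathbf Q_p$ be finite, with ring of integers $\mathcal O$ and uniformizer $\varpi$. Write $\ell$ for length over $\mathcal O$, and normalize $\operatorname{ord}\varpi=1$. The order of a matrix is the least order of its entries.

Let $T$ be a finite flat local $\mathcal O$-algebra and $\lambda:T\to\mathcal O$ an augmentation with kernel $\mathfrak p$. Put $\operatorname{Cot}(T)=\mathfrak p/\mathfrak p^2$ and $\eta(T)=\lambda(\operatorname{Ann}\mathfrak p)$. When $\operatorname{Cot}(T)$ is finite, the *Wiles defect* is
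$$\delta_\lambda(T)=\ell(\operatorname{Cot}T)-\ell(\mathcal O/\eta(T)).$$
In [BKM1] this number is divided by the ramification index of $\mathcal O$.

### Previous results

For Hecke algebras of quaternion algebras over $\mathbf Q$, [BKM1] proves that $\delta_\lambda=\sum_q2n_q$. The sum runs over the primes dividing the discriminant, and $n_q$ is the largest integer such that the local Galois representation is scalar modulo $\varpi^{n_q}$. Only primes $q\equiv1\pmod p$ contribute.

The sequel [BKM2] removes the auxiliary hypotheses and treats totally real fields and unipotent conditions. It also shows that the defect is a sum of local defects when the local deformation rings are Cohen–Macaulay. Iyengar, Khare and Manning [IKM1, IKM2] develop the theory in higher codimension and compute the two terms of the defect separately. Determinantal rings are treated in [Det]. To my knowledge, all earlier formulas at Steinberg primes are in rank two.

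The Steinberg deformation ring was known to be Cohen–Macaulay, with explicit equations, for $n=2$ by Shotton [Sh1] and for $n=3$ by Funck and Shotton [FS]. On the geometric side, Haiman [Ha] proved that the punctual Hilbert scheme of the plane is Cohen–Macaulay. Ginzburg [Gi] proved this for the normalized commuting variety in characteristic zero. Sempliner and Yang [SY] recently proved that the commuting scheme itself is normal and Cohen–Macaulay.

### The local invariant

**Throughout, $2\le n<p$.** Let $K$ be a finite extension of $\mathbf Q_l$ with residue field of order $q\equiv1\pmod p$. Choose an arithmetic Frobenius $\sigma$ and a generator $\tau$ of tame inertia.

Call $\rho:G_K\to\mathrm{GL}_n(\mathcal O)$ *Steinberg* if inertia acts unipotently and $N=\log\rho(\tau)$ satisfies $N^{n-1}\neq0$. Then $\rho(\sigma)=\alpha\Phi$, where $\alpha\in\mathcal O^\times$, the eigenvalues of $\Phi$ are $1,q,\dots,q^{n-1}$, and $\Phi N=qN\Phi$. We impose no condition on $\bar\rho$; it may be trivial. Define
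$$\Lambda_\rho=M_n(\mathcal O)+\frac1{q-1}\mathcal O[\Phi,N]+\{Z\in M_n(E):Z\Phi=q\Phi Z,\ [N,Z]\in\mathcal O[\Phi]\}$$
and
$$d(\rho)=n\operatorname{ord}(q-1)+\operatorname{ord}(N^{n-1})-\ell\big(\Lambda_\rho/M_n(\mathcal O)\big).$$

Let $R^{\rm St}$ be the Steinberg lifting ring of $\bar\rho$ [Ta]. It is the reduced, $\mathcal O$-flat quotient of the universal lifting ring whose $\overline E$-points are the lifts with unipotent inertia and Frobenius eigenvalues in the ratio $1:q:\dots:q^{n-1}$.

### The global setting

Let $F/F^+$ be an imaginary CM field in which $p$ is unramified. Let $S=S_p\sqcup Q\sqcup\Sigma$ be a finite set of finite places of $F^+$, all split in $F$, where $S_p$ is the set of places above $p$. Choose a place of $F$ above each of them.

Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbf A_F)$, unramified outside $S$. Let $\rho:G_F\to\mathrm{GL}_n(\mathcal O)$ be its Galois representation, with $E$ large enough. Assume that $\bar\rho(G_{F(\zeta_p)})$ is adequate [Th]. We make the following local assumptions and choose lifting rings $R_v$ accordingly.

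* For $v\in S_p$, $\rho_v$ is Fontaine–Laffaille and $R_v$ is the corresponding ring [CHT, §2.4.1].
* For $v\in Q$, we have $q_v\equiv1\pmod p$, $\rho_v$ is Steinberg, and $R_v=R^{\rm St}$.
* For $v\in\Sigma$, either $\rho_v$ is minimally ramified and $R_v$ is the minimally ramified ring [CHT, §2.4.4], or $p\ge2n+2$ and $R_v$ is the unrestricted lifting ring.

Let $R$ be the polarized deformation ring of [CHT] with these conditions. Consider all $\pi'$ as above whose Galois representations are deformations of this type. At places of $Q$ they are unramified twists of the Steinberg representation. Let $\mathbf T\subset\prod_{\pi'}\overline E$ be the $\mathcal O$-algebra generated by their Hecke eigenvalues at split places outside $S$. There is a surjection $R\to\mathbf T$, and $\pi$ defines $\lambda:\mathbf T\to\mathcal O$.

### New results

**Theorem A.**

1. The map $R\to\mathbf T$ is an isomorphism.
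2. The Wiles defect is
$$\delta_\lambda(\mathbf T)=\sum_{v\in Q}d(\rho_v).$$
3. Suppose $p\ge2n+2$, and let $\mathbf T'$ be the Hecke algebra with no restriction at $Q$. Then
$$\ell(\mathcal O/\eta(\mathbf T'))-\ell(\mathcal O/\eta(\mathbf T))=\sum_{v\in Q}\big(n\operatorname{ord}(q_v-1)+\operatorname{ord}(N_v^{n-1})\big).$$

**Proposition B.**

1. If $n=2$, then $d(\rho)=2n_q$, the local term of [BKM1].
2. Suppose $\Phi=\operatorname{diag}(q^{n-1},\dots,1)$. Let $m_1\ge\dots\ge m_{n-1}$ be the orders of the superdiagonal entries of $N$, in decreasing order, and let $t=\operatorname{ord}(q-1)$. Then
$$d(\rho)=\sum_{j=1}^{n-1}\big(\min(t,\operatorname{ord}N^j)+\min(jt,m_j)\big).$$

Let $\mathcal P$ be the coordinate ring over $\mathcal O$ of the affine space of pairs of matrices $(\Phi,N)$ with $\operatorname{tr}\Phi=\sum_{i=0}^{n-1}q^i$. Let $A=\mathcal P/I$, where $I$ is generated by the entries of $\mu=\Phi N-qN\Phi$ and by
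$$\operatorname{tr}(\Phi^aN^b)\quad(a\ge0,\ b\ge1),\qquad \operatorname{tr}\Phi^a-\sum_{i=0}^{n-1}q^{ia}\quad(a\ge1).$$

**Theorem C.** The ring $A$ is a normal Cohen–Macaulay domain, flat over $\mathcal O$ of relative dimension $n^2-1$, with reduced special fibre. The ring $R^{\rm St}$ is a power series ring in one variable over a completed local ring of $A$.

**Theorem D.** Let $k$ be an algebraically closed field of characteristic $p>n$, and let $X,Y$ be generic $n\times n$ matrices. Then
$$k[X,Y]\big/\big([X,Y],\ \operatorname{tr}(X^aY^b)\text{ for }a+b>0\big)$$
is a Cohen–Macaulay domain of dimension $n^2-1$.

Theorem A(2) and A(3) are new for every $n\ge3$, and Theorems C and D for every $n\ge4$. We do not compute the defect of modules of automorphic forms, which [BKM1] also does for $n=2$.

The key step is a vanishing theorem for logarithmic forms on the Springer resolution (§2). The Koszul complexes we use appear in [Gi] and [GNR], and their relation to Hochschild homology in [BCHN]. Bounding that homology by the noncommutative Springer resolution is an idea I know from work of O. Propp. The reduction in Lemma 2.4 is a geometric form of the modular law [AN]. Flag resolutions of deformation rings are used in [Ta], [Sn] and [FS].

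## 2. A vanishing theorem

In §§2–3 we work over $k$ as in Theorem D. Let $G=\mathrm{GL}(V)$ with $\dim V=n$. Let $B$ be the upper triangular subgroup, with Lie algebra $\mathfrak b$ and nilradical $\mathfrak n$. On $G/B$ let $V_1\subset\dots\subset V_n=V$ be the universal flag, and put $L_i=V_i/V_{i-1}$. We omit pullbacks of vector bundles from the notation.

For $J\subset\{1,\dots,n-1\}$ put
$$\mathfrak n_J=\{X\in\mathfrak n:X_{i,i+1}=0\ (i\in J)\},\qquad \mathfrak b_J=\{X\in\mathfrak b:X_{ii}=X_{i+1,i+1}\ (i\in J)\}.$$
Let $\widetilde{\mathcal N}=G\times^B\mathfrak n$ and $M_J=G\times^B\mathfrak n_J$. The divisors $D_i=M_{\{i\}}$ cross normally, and $\mathscr O(-D_i)=L_i^{-1}L_{i+1}$. Put
$$D_J=\sum_{i\in J}D_i,\qquad D=\sum_{i=1}^{n-1}D_i,\qquad\mathcal L=\mathscr O(-D)=L_1^{-1}L_n.$$

For a smooth variety $M$, a normal crossing divisor $D'$ and a vector bundle $\mathcal V$, define
$$\operatorname{amp}(M,D';\mathcal V)=\sup\{j-i:H^j(M,\Omega^i(\log D')\otimes\mathcal V)\ne0\}.$$
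We omit $D'$ when it is zero.

**Theorem 2.1.** For every $J$, the numbers $\operatorname{amp}(M_J;\mathscr O)$, $\operatorname{amp}(\widetilde{\mathcal N},D_J;\mathscr O)$ and $\operatorname{amp}(\widetilde{\mathcal N},D;\mathcal L)$ are at most $0$.

### Koszul complexes

Let $P$ be a parabolic subgroup, equal to $B$ unless indicated otherwise. Let $\mathfrak u,\mathfrak v,\mathfrak w\subset\mathfrak g$ be $P$-stable subspaces with $[\mathfrak u,\mathfrak v]\subset\mathfrak w$. On $G\times^P(\mathfrak u\times\mathfrak v)$, with coordinates $X\in\mathfrak u$ and $Y\in\mathfrak v$, the commutator $[Y,X]$ is a section of the bundle $\mathfrak w$. Write $K(\mathfrak u,\mathfrak v;\mathfrak w)$ for the derived global sections of its Koszul complex. The cohomology groups are finite bigraded $k[X,Y]$-modules, and $H^0$ is an algebra.

For $M=G\times^P\mathfrak u$, consider the complex with $\Omega^i_M\otimes k[Y]$ in degree $-i$, whose differential is contraction with the vector field of $Y\in\mathfrak g$. It is the Koszul complex of that vector field on $M\times\mathfrak g$. Write $K(M)$ for its derived global sections. Define $K(\widetilde{\mathcal N},D_J)$ in the same way with logarithmic forms.

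The image of the vector field in the tangent bundle of $G/P$ is a regular section cutting out $Y\in\mathfrak p$. On that locus the vector field is $[Y,X]$. In the logarithmic case its residues are $Y_{ii}-Y_{i+1,i+1}$ for $i\in J$, again a regular sequence. So we have quasi-isomorphisms, already at the level of sheaves,
$$K(G\times^P\mathfrak u)\simeq K(\mathfrak u,\mathfrak p;\mathfrak u),\qquad K(\widetilde{\mathcal N},D_J)\simeq K(\mathfrak n,\mathfrak b_J;\mathfrak n_J).\tag{2.1}$$

Setting $Y=0$ kills the contraction. By the graded Nakayama lemma, $\operatorname{amp}$ is therefore the top cohomological degree of the corresponding complex $K$, twisted by $\mathcal V$. We call a complex *connective* if it has no cohomology in positive degrees.

### Three estimates

**Lemma 2.2.** If $L=\prod L_i^{\nu_i}$, then $\operatorname{amp}(\widetilde{\mathcal N};L)\le s:=\sum_{i<j}\max(0,\nu_i-\nu_j)$.

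*Proof.* We use three results of Bezrukavnikov, Mirković and Rumynin. They hold for $p>n$, and we suppress Frobenius twists.

(i) The sheaf $\mathcal D$ of crystalline differential operators on $G/B$ has no higher cohomology. It is an Azumaya algebra on $\widetilde{\mathcal N}$, split on the formal neighbourhood of the zero section [BMR1].

(ii) There is a $\mathbf G_m$-equivariant tilting generator $\mathcal E$ on $\widetilde{\mathcal N}$. Its restriction to that neighbourhood has, up to duality, the same indecomposable summands as a splitting bundle [BM, §§1.5–1.6].

(iii) For a regular weight $\xi$, put $\Gamma_\xi=R\Gamma(G/B,\mathscr O(\xi)\otimes\mathcal D)$. If $\xi,\xi'$ lie in the same $p$-alcove, an exact translation functor takes $\Gamma_\xi$ to $\Gamma_{\xi'}$. If $\xi'>\xi$ is the reflection of $\xi$ in a wall of its alcove, there is an exact triangle $\Gamma_\xi\to\Theta\to\Gamma_{\xi'}$. Here $\Theta$ is the image of either outer term under an exact functor, namely translation to the wall and back [BMR1, §6.1], [BMR2, §2.2].

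By (iii), crossing a wall upward does not raise the top degree of $\Gamma_\xi$, and crossing downward raises it by at most one. Dominant weights are those with $\nu_1\le\dots\le\nu_n$, so a minimal gallery from $0$ to $p\nu$ crosses $s$ walls downward. Hence $H^j(G/B,L^p\otimes\mathcal D)=0$ for $j>s$. By (i), (ii), the theorem on formal functions and the grading, $\operatorname{Ext}^j(\mathcal E,\mathcal E\otimes L)=0$ for $j>s$.

Let $\mathcal A=\operatorname{End}\mathcal E$, and let $\Delta$ be the diagonal of $\widetilde{\mathcal N}$. Morita invariance of Hochschild homology gives
$$R\Gamma(\mathbf L\Delta^*\Delta_*\mathscr O\otimes L)\simeq\mathcal A\otimes^{\mathbf L}_{\mathcal A\otimes\mathcal A^{\rm op}}R\operatorname{Hom}(\mathcal E,\mathcal E\otimes L),$$
which lies in degrees $\le s$.

It remains to check that $\mathbf L\Delta^*\Delta_*\mathscr O\simeq\bigoplus\Omega^i[i]$ in our characteristic. Where $g=1+Y$ is invertible, pull the diagonal back along $(x,Y)\mapsto(x,gx)$. The condition that $g$ fix the flag is transversal. The remaining equation is the vanishing of $gXg^{-1}-X=[Y,X]g^{-1}\in\mathfrak n$. So the derived pullback is the Koszul complex in (2.1), and we conclude by setting $Y=0$. ∎

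**Lemma 2.3.** For a vector bundle $\mathcal V$ on $G/P$, we have $\operatorname{amp}(T^*(G/P);\mathcal V)\le\operatorname{amp}(\widetilde{\mathcal N};\mathcal V)$.

*Proof.* Let $\mathfrak u$ be the nilradical of $\mathfrak p$. Put $T=G\times^P\mathfrak u=T^*(G/P)$, $M=G\times^B\mathfrak u$ and $e=\dim P/B$. Then $f:M\to T$ is a $P/B$-bundle, and $M\subset\widetilde{\mathcal N}$ has codimension $e$ with normal bundle $\Omega^1_f$.

Let $g:\widetilde{\mathcal N}\to G/P\times\mathfrak g$ be the projection. Pullback, the Gysin map, restriction and trace (see [CR]) give maps on $G/P\times\mathfrak g$:
$$\Omega_T^i\to Rf_*\Omega_M^i\to Rg_*\Omega_{\widetilde{\mathcal N}}^{i+e}[e]\to Rf_*\Omega_M^{i+e}[e]\to\Omega_T^i.$$
The composite is an endomorphism of a sheaf. Forms on $T$ extend locally to $G/P\times\mathfrak g$. By the projection formula, the composite is therefore multiplication by $f_*c_e(\Omega_f^1)=\pm|W_P|$, where $W_P$ is the Weyl group of the Levi subgroup. This is a unit. Thus $\Omega^i_T$ is a direct summand of the middle term. Tensor with $\mathcal V$ and take cohomology. ∎

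We also use the projective bundle and blow-up formulas, which hold in every characteristic [Gr]. For the bundle $\mathbf P(\mathcal W)\to M$ of lines in $\mathcal W$, they give
$$\operatorname{amp}(\mathbf P(\mathcal W);\mathcal V)=\operatorname{amp}(M;\mathcal V),\qquad\operatorname{amp}(\mathbf P(\mathcal W);\mathcal V(1))=\operatorname{amp}(M;\mathcal V\otimes\mathcal W^*).\tag{2.2}$$
For the blow-up along a smooth centre $Z$, the derived direct image of $\Omega^i$ has $\Omega_M^i$ as a summand. Its other cohomology sheaves are $\Omega_Z^{i-s}$ in degree $s$, for $0<s<\operatorname{codim}Z$. Hence
$$\operatorname{amp}(M;\mathcal V)\le\operatorname{amp}(\mathrm{Bl}_ZM;\mathcal V)\le\max\big(\operatorname{amp}(M;\mathcal V),\operatorname{amp}(Z;\mathcal V)\big).\tag{2.3}$$

**Lemma 2.4.** Let $a(J)$ be the least positive integer not in $J$. Then $\operatorname{amp}(M_J;\mathscr O)\le0$. For $1\le m\le n$ with $m\notin J$,
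$$\operatorname{amp}(M_J;L_1^{-1}\otimes V_m)\le a(J)-1+n-m.$$

*Proof.* Let $\mathcal V$ be $\mathscr O$ or $L_1^{-1}\otimes V_m$, and write $\operatorname{amp}(\mathfrak u)$ for $\operatorname{amp}(G\times^B\mathfrak u;\mathcal V)$. The set $J$ divides $\{1,\dots,n\}$ into intervals, with $i$ and $i+1$ in the same interval when $i\in J$.

Call $\mathfrak u\subset\mathfrak n$ *elementary* if it arises as follows. Choose a refinement of this division. For each diagonal block, require either that it vanish (first kind) or that its superdiagonal vanish (second kind). Blocks of size at most two count as the first kind. Then $\mathfrak n_J$ is elementary. If all blocks are of the first kind, $\mathfrak u$ is the nilradical of a parabolic subalgebra.

We prove the bounds for all elementary $\mathfrak u$, by induction on the total size of the blocks of the second kind.

Suppose first that $\mathfrak u$ is the nilradical of $\mathfrak p$. The first block has size $a\le a(J)$. By (2.2) and Lemma 2.3, $\operatorname{amp}(\mathfrak u)$ is at most $\operatorname{amp}(\widetilde{\mathcal N};\mathscr O)\le0$ in the first case, and at most $\operatorname{amp}(\widetilde{\mathcal N};V_a^*\otimes V_m)$ in the second. Lemma 2.2 gives the bound $i-1$ for $L_i^{-1}$, and $(i-1)+(n-j)$ for $L_i^{-1}L_j$. Filter $V_a^*$ and $V/V_m$ by line bundles and use $0\to V_m\to V\to V/V_m\to0$. This gives the bound $a-1+n-m$.

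Now take a block of the second kind, of size $b\ge3$. Let $W_1\subset\dots\subset W_b$ be its flag, with $W_i=0$ for $i\le0$. For $1\le t\le b-1$, define $\mathfrak u_t$ by replacing the condition on this block with
$$XW_i\subset W_{i-2}\ \ (i\le t),\qquad XW_b\subset W_{t-1}.$$
Define $\mathfrak u_t'$ in the same way, but impose the first condition only for $i<t$.

Then $\mathfrak u_{b-1}=\mathfrak u$, and in $\mathfrak u_1$ the block vanishes. In $\mathfrak u_t'$ it is replaced by a block of size $t-1$ with zero superdiagonal, followed by a zero block. So the induction hypothesis applies to $\mathfrak u_1$ and to every $\mathfrak u'_t$. It suffices to prove
$$\operatorname{amp}(\mathfrak u_t)\le\max\big(\operatorname{amp}(\mathfrak u_t'),\operatorname{amp}(\mathfrak u_{t-1})\big)\qquad(2\le t\le b-1).$$

None of $\mathfrak u'_t$, $\mathfrak u_{t-1}$ and $\mathcal V$ involves $W_t,\dots,W_{b-1}$. Forgetting these subspaces makes $G\times^B\mathfrak u'_t$ a flag bundle over a smooth variety $M'$. On $M'$, the matrix $X$ induces
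$$\phi:\mathcal W=W_b/W_{t-1}\to W_{t-1}/W_{t-2},$$
which vanishes transversally along a smooth subvariety $Z$. The variety $G\times^B\mathfrak u_{t-1}$ is a flag bundle over $Z$. The variety $G\times^B\mathfrak u_t$ is a flag bundle over the variety $H\subset\mathbf P(\mathcal W)$ of lines killed by $\phi$.

Consider pairs consisting of a hyperplane of $\mathcal W$ killed by $\phi$ and a line in it. They form the blow-up of $H$ along $\mathbf P(\mathcal W)|_Z$, and they also form a projective bundle over $\mathrm{Bl}_ZM'$. The inequality now follows from (2.2) and (2.3). ∎

### Proof of Theorem 2.1

For a normal crossing divisor $D'+D_m$ there are exact sequences
$$0\to\Omega^i(\log D')\to\Omega^i(\log(D'+D_m))\to\Omega^{i-1}_{D_m}(\log D')\to0,$$
$$0\to\Omega^i(\log(D'+D_m))(-D_m)\to\Omega^i(\log D')\to\Omega^i_{D_m}(\log D')\to0.$$
Applying them repeatedly gives, for disjoint $J$ and $J'$,
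$$\operatorname{amp}(\widetilde{\mathcal N},D_{J\cup J'};\mathcal V(-D_{J'}))\le\max_{J_1\subset J,\ J_2\subset J'}\big(\operatorname{amp}(M_{J_1\cup J_2};\mathcal V)-|J_1|+|J_2|\big).\tag{2.4}$$
Lemma 2.4 and (2.4) prove the first two assertions of the theorem.

Write $c(\mathcal V)=\operatorname{amp}(\widetilde{\mathcal N},D;\mathcal V)$ and $c_m(\mathcal V)=\operatorname{amp}(\widetilde{\mathcal N},D-D_m;\mathcal V)$. Use the first sequence, and bound its last term by the second. This gives
$$c(\mathcal V)\le\max\big(c_m(\mathcal V),\ c(\mathcal V(-D_m))-2\big).\tag{2.5}$$

Since $a(J_1)-1\le|J_1|$, Lemma 2.4 with $m=n$ and (2.4) give $c(L_1^{-1})\le0$. For $0\le m\le n-1$ put
$$\mathcal U_m=L_1^{-1}\otimes V_m\otimes L_{m+1}^{-1}L_n=(L_1^{-1}\otimes V_m)(-D_{m+1}-\dots-D_{n-1}).$$
For $m\ge1$, apply (2.4) with $J=\{1,\dots,m-1\}$ and $J'=\{m+1,\dots,n-1\}$. Here $a(J_1\cup J_2)-1\le|J_1|$ and $|J_2|\le n-m-1$. So Lemma 2.4 gives
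$$c_m(\mathcal U_m)\le2(n-m)-1.$$

There is an exact sequence $0\to\mathcal U_{m-1}\to\mathcal U_m(-D_m)\to\mathcal L\to0$, and $\mathcal U_0=0$. By (2.5) and induction on $m$,
$$c(\mathcal U_m)\le\max\big(2(n-m)-1,\ c(\mathcal L)-2\big).$$
Finally, the sequence $0\to\mathcal U_{n-1}\to L_1^{-1}\otimes V\to\mathcal L\to0$ gives
$$c(\mathcal L)\le\max\big(0,\ c(\mathcal U_{n-1})-1\big)\le\max\big(0,\ c(\mathcal L)-3\big).$$
Since $c(\mathcal L)<\infty$, it follows that $c(\mathcal L)\le0$. ∎

## 3. Proof of Theorem D

Let $C$ be the commuting scheme. It is irreducible of dimension $n^2+n$ [MT]. The variety of commuting nilpotent pairs is irreducible of dimension $n^2-1$ [Ba]. Put $\mathfrak n'=[\mathfrak n,\mathfrak n]$ and
$$\mathcal S=K(\mathfrak n,\mathfrak n;\mathfrak n'),\qquad\mathcal R=K(\mathfrak b,\mathfrak b;\mathfrak n).$$
Let $x_i,y_i$ be the diagonal entries of $X,Y\in\mathfrak b$.

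We use the following observation. If a connective complex $\mathcal M$ over $k[X,Y]$ has support of codimension at least $c$, then $R\operatorname{Hom}(\mathcal M,k[X,Y])[c]$ lies in degrees $\ge0$. If this dual is also connective, then both complexes are Cohen–Macaulay modules placed in degree zero.

**Step 1: $\mathcal S$ is a Cohen–Macaulay domain.** By (2.1), $K(\widetilde{\mathcal N},D)=\mathcal S\otimes k[\operatorname{tr}Y]$. So Theorem 2.1 shows that $\mathcal S$ and its twist by $\mathcal L$ are connective.

On $\mathcal Z=G\times^B(\mathfrak n\times\mathfrak n)$ we have
$$\dim\mathcal Z-\dim\mathfrak n'=n^2-1,\qquad\omega_{\mathcal Z}\otimes\det\mathfrak n'=\det(\mathfrak n/\mathfrak n')^{-1}=\mathcal L.\tag{3.1}$$
By Grothendieck duality, the twist by $\mathcal L$ is the dual of $\mathcal S$ with $c=n^2+1$. Hence $\mathcal S$ is a Cohen–Macaulay algebra of dimension $n^2-1$.

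Where $X$ is regular we have $[X,\mathfrak n]=\mathfrak n'$. Over this locus $\operatorname{Spec}\mathcal S$ is therefore the smooth irreducible variety of pairs with $X$ regular nilpotent and $Y\in Xk[X]$. This locus is dense, so $\mathcal S$ is a domain.

**Step 2: the ring $\mathcal R$.** This step is Ginzburg's theorem [Gi] in our characteristic. Cutting $\mathcal R$ by $x_1,\dots,x_n$ gives $K(\widetilde{\mathcal N})$, so $\mathcal R$ is connective. The computation analogous to (3.1) shows that it is self-dual. So $\mathcal R$ is a Cohen–Macaulay algebra of dimension $n^2+n$.

Where $X$ is regular we have $[X,\mathfrak b]=\mathfrak n$. There $\operatorname{Spec}\mathcal R$ is the smooth irreducible variety classifying $X$, an ordering of its eigenvalues, and $Y\in k[X]$. The group $\mathrm{GL}_2$ acts by linear substitutions in $X$ and $Y$. So $\operatorname{Spec}\mathcal R$ is smooth over the open set $U\subset C$ where some $aX+bY$ is regular.

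The complement of $U$ has codimension at least three. To see this, consider the pairs with $r$ distinct joint eigenvalues of given multiplicities. By [Ba] they form an irreducible set of dimension $n^2+r$, and this set meets $U$. That settles $r\le n-2$. For $r=n-1$, a pair lies outside $U$ only if it is scalar on its two-dimensional block, which has codimension three in the stratum. For $r=n$, every pair lies in $U$.

Thus $\mathcal R$ is a normal domain. It is the integral closure of $k[C_{\rm red}]$ in a Galois extension with group $W=S_n$, so $W$ acts on it.

**Step 3: invariants.** We claim that
$$\mathcal R^W=k[C],\qquad\mathcal R^{W_1}=k[C][x_1,y_1],\tag{3.2}$$
where $W_1$ is the stabilizer of $1$. The first equality also follows from [SY].

The complex $K(G\times^B\mathfrak b)=K(\mathfrak b,\mathfrak b;\mathfrak b)$ has a filtration with pieces $\mathcal R\otimes\bigwedge^j(\mathfrak b/\mathfrak n)^*[j]$. So its $H^0$ is $\mathcal R$.

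The map $f:G\times^B\mathfrak b\to G\times^P\mathfrak p$ is proper, between smooth varieties of the same dimension. The wedge product makes both complexes of forms self-dual. The dual of $f^*$ is thus a trace map
$$f_*:\mathcal R\to H^0K(G\times^P\mathfrak p).$$
Where $X$ is regular semisimple, $f$ is étale with Galois group $W_P$, and $f_*$ is the usual trace. As $\mathcal R$ is a domain, $f^*f_*=\sum_{w\in W_P}w$ everywhere. Hence $\mathcal R^{W_P}$ is the image of $f^*$.

For $P=G$ we have $H^0K(\mathfrak g)=k[C]$, and $f_*f^*$ is multiplication by $f_*1$. This function equals $n!$ on a dense open set, so it is a unit. Thus $f^*$ is injective, which proves the first equality.

Now let $P$ be the stabilizer of a line, and put $\mathcal Q=V/V_1$ on $\mathbf P^{n-1}$. Then $\mathfrak p^*=\mathscr O\oplus(V^*\otimes\mathcal Q)$. The terms of the complex computing $K(\mathfrak p,\mathfrak p;\mathfrak p)$ on $\mathbf P^{n-1}$ are sums of tensor products of symmetric and exterior powers of $\mathcal Q$.

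By the Euler sequence, each such product has a left resolution whose $j$-th term is a sum of copies of $\mathscr O(-j)$. So it has no higher cohomology, and its sections come from the same product with $V$ in place of $\mathcal Q$. Therefore $H^0K(\mathfrak p,\mathfrak p;\mathfrak p)$ is a quotient of $k[X,Y,x_1,y_1]$. This proves the second equality.

**Step 4: one reflection.** Let $s_i=(i\ i{+}1)$, with eigenspaces $\mathcal R^\pm$. Put $x=x_i-x_{i+1}$ and $y=y_i-y_{i+1}$. Let $\mathfrak q_i\subset\mathcal R$ be the ideal of functions vanishing at all points over $U$ with $x=y=0$. We claim that
$$\mathfrak q_i\subset\mathcal R^-+(x,y)\mathcal R.\tag{3.3}$$

Where $X$ is regular, $x$ defines a smooth divisor and $\mathcal R^-=x\mathcal R^+$. Also $y\in x\mathcal R^+$, because $Y$ is a polynomial in $X$. So the sequence of sheaves
$$0\to\mathcal R^+\xrightarrow{(y,-x)}(\mathcal R^-)^2\xrightarrow{(x,y)}\mathfrak q_i\cap\mathcal R^+\to0$$
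is exact there. By $\mathrm{GL}_2$-symmetry it is exact on $U$.

By Step 2, $\mathcal R$ has depth at least three along $C\setminus U$. Hence $H^1(U,\mathcal R^+)=0$ and $H^0(U,\mathcal R^-)=\mathcal R^-$. It follows that $\mathfrak q_i\cap\mathcal R^+=(x,y)\mathcal R^-$, which gives (3.3).

**Step 5: the map $\mathcal R\to\mathcal S$.** Filter $K(\widetilde{\mathcal N},D_J)$ by the number of logarithmic poles. The graded pieces are the $K(M_{J_1})[|J_1|]$ for $J_1\subset J$, and every $K(M_{J_1})$ is connective. So we have exact sequences, compatible as $J$ varies,
$$\bigoplus_{i\in J}H^0K(D_i)\to\mathcal R/(x_1,\dots,x_n)\to H^0K(\widetilde{\mathcal N},D_J)\to0.$$
Thus $\mathcal R\to\mathcal S$ is surjective. Its kernel is generated by $\operatorname{tr}Y$ and the kernels of the maps $\mathcal R\to H^0K(\widetilde{\mathcal N},D_i)$.

Put $\mathcal R_i=K(\mathfrak b_{\{i\}},\mathfrak b_{\{i\}};\mathfrak n_{\{i\}})$. Cutting it by the $x_j$ with $j\ne i$ gives $K(\widetilde{\mathcal N},D_i)$. By Nakayama's lemma, $\mathcal R_i$ is connective and the restriction $\mathcal R\to H^0\mathcal R_i$ is surjective. Evaluation at points shows that the kernel of this restriction lies in $\mathfrak q_i$. So the kernel of $\mathcal R\to H^0K(\widetilde{\mathcal N},D_i)$ lies in $\mathfrak q_i+(x_1,\dots,x_n)$. By (3.3),
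$$\ker(\mathcal R\to\mathcal S)\subset(x_1,\dots,x_n,y_1,\dots,y_n)\mathcal R+\sum_i(1-s_i)\mathcal R.\tag{3.4}$$

**Step 6: conclusion.** Over a nilpotent pair with $X$ regular, $\operatorname{Spec}\mathcal R$ has a single point. Since $\mathcal S$ is a domain, the map $\mathcal R\to\mathcal S$ is $W$-invariant. Averaging over $W$ shows that $k[C]=\mathcal R^W\to\mathcal S$ is surjective.

Let $f$ lie in its kernel, and average (3.4) over $W$. We find that $f$ is the average of $x_1g+y_1g'$ for some $g,g'\in\mathcal R^{W_1}$. The average of $x_1^ay_1^b$ is $\operatorname{tr}(X^aY^b)/n$. By (3.2), $f$ lies in the ideal generated by these traces with $a+b>0$. These traces vanish in $\mathcal S$. So $\mathcal S$ is the ring of Theorem D, and Step 1 completes the proof. ∎

## 4. Proof of Theorem C

Put $\Phi_0=\operatorname{diag}(q^{n-1},\dots,1)$. Every geometric point of $\operatorname{Spec}A_E$ is conjugate to some $(\Phi_0,\sum t_iE_{i,i+1})$. So the reduced generic fibre is a vector bundle over the conjugacy class of $\Phi_0$, and is smooth and irreducible.

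Every orbit closure in the generic fibre contains $(\Phi_0,0)$, which extends to an $\mathcal O$-point. So every nonempty closed $\mathrm{GL}_n$-stable subset of $\operatorname{Spec}A$ meets the special fibre. Consequently:

> (∗) A finite equivariant $\mathcal P$-module $M$, supported on $\operatorname{Spec}A$ and satisfying $M/\varpi M=0$, is zero.

Let $\mathcal Z_{\mathcal O}=\mathrm{GL}_n\times^B((\Phi_0+\mathfrak n)\times\mathfrak n)$, with coordinates $(\Phi,N)$. On it, $\mu$ is a section of $\mathfrak n'$. Let $\mathcal K$ be its Koszul complex.

Put $\Phi=1+Y$ and $N=X$. Since $q\equiv1\pmod\varpi$, we have $R\Gamma(\mathcal K)\otimes^{\mathbf L}_{\mathcal O}k=\mathcal S$. By (∗), $R\Gamma(\mathcal K)$ is concentrated in degree zero, and $H^0(\mathcal K)$ is $\mathcal O$-flat.

The ideal $I$ maps to zero in $H^0(\mathcal K)$. Indeed, the trace equations vanish on $\mathcal Z_{\mathcal O}$, and the entries of $\mu$ are Koszul boundaries. By Theorem D, the map $A\to H^0(\mathcal K)$ is an isomorphism modulo $\varpi$. By flatness and (∗), it is an isomorphism.

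Duality and (3.1) give $R\operatorname{Hom}_{\mathcal P}(A,\mathcal P)[n^2]\simeq R\Gamma(\mathcal K\otimes\mathcal L)$. This is concentrated in degree zero, by Step 1 of §3 and (∗). So $A$ is Cohen–Macaulay of codimension $n^2$ in $\mathcal P$, and
$$\omega_A:=\operatorname{Ext}^{n^2}_{\mathcal P}(A,\mathcal P)\cong H^0(\mathcal K\otimes\mathcal L).\tag{4.1}$$

Let $U^{\rm reg}\subset\operatorname{Spec}A$ be the open set where $N^{n-1}\ne0$. There the flag is determined by $N$, and $a\mapsto aN-qNa$ maps $\mathfrak n$ onto $\mathfrak n'$. So $U^{\rm reg}$ is smooth over $\mathcal O$. It is dense in both fibres. Its generic fibre is a single free orbit, so $U^{\rm reg}_E\cong\mathrm{PGL}_{n,E}$.

It follows that $A$ is reduced, hence a domain with smooth generic fibre. It is regular in codimension one, hence normal.

Let $\widehat A$ be the completion at the point defined by $\bar\rho$. The formulas $\sigma\mapsto\alpha(1+z)\Phi$ and $\tau\mapsto\sum_{j<n}N^j/j!$ define a lift of $\bar\rho$ over $\widehat A[[z]]$. The resulting map from the universal lifting ring is surjective: the trace of Frobenius recovers $z$ because $\operatorname{tr}\Phi$ is a unit, and the logarithm recovers $N$. The target is reduced and flat and has the required $\overline E$-points. So it equals $R^{\rm St}$. ∎

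By excellence, $R^{\rm St}$ is a normal domain. This remains true after enlarging $\mathcal O$.

## 5. The defect in terms of Koszul complexes

This section recasts the local–global principle of [BKM2] and [IKM1] in a form suited to (4.1).

Let $T=\mathcal P/I$ be Cohen–Macaulay and $\mathcal O$-flat, where in this section $\mathcal P$ is any power series ring over $\mathcal O$ and $I$ has height $c$. For $f=(f_1,\dots,f_c)\in I^c$, the map from the Koszul complex of $f$ to $T$ induces
$$\gamma_f:\operatorname{Ext}^c_{\mathcal P}(T,\mathcal P)\to\mathcal P/(f)\to T.$$
If $f=ag$ for a matrix $a$ and $g\in I^c$, then $\gamma_f=\det(a)\gamma_g$. The map $\gamma_f$ is an isomorphism wherever $f$ generates $I$. Put
$$\mathfrak d_T=\sum_f\operatorname{im}\gamma_f.$$
In particular, $\mathfrak d_T=T$ if $T$ is a complete intersection.

There is a second description. Choose a free resolution $F_\bullet$ of $T$ of length $c$ with $F_0=\mathcal P$. Choose a chain map $u:\bigwedge^\bullet F_1\to F_\bullet$ from the Koszul complex, lifting the identity. Then $\mathfrak d_T$ is generated by the entries of $u_c$. The definition also makes sense over a polynomial ring, and this description shows that it commutes with completion.

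**Lemma 5.1.**

1. The ideal $\mathfrak d_T$ does not depend on the presentation, and $\mathfrak d_{T\widehat\otimes T'}$ is generated by $\mathfrak d_T\mathfrak d_{T'}$.
2. If $(\varpi,y)$ is a regular sequence in $T$, then $\mathfrak d_{T/y}$ is the image of $\mathfrak d_T$.
3. If $T$ is finite over $\mathcal O$ and $\operatorname{Cot}(T)$ is finite, then $\delta_\lambda(T)=\ell(\mathcal O/\lambda(\mathfrak d_T))$.

*Proof.* For the product formula, take tensor products of the resolutions and of the maps $u$. The case $T'=\mathcal O[[z]]/(z)$ shows that adding a variable to a presentation does not change $\mathfrak d_T$. Any two presentations have a common enlargement, so (1) follows.

For (2), choose a presentation in which $y$ is the image of a variable. Reduce $F_\bullet$ and $u$ modulo that variable.

For (3), write $\mathcal P=\mathcal O[[z_1,\dots,z_c]]$ with $\lambda(z_i)=0$. On $\mathcal O$-finite flat modules, duality identifies $\operatorname{Ext}^c_{\mathcal P}(-,\mathcal P)$ with the $\mathcal O$-dual $(-)^*$. So $\lambda\gamma_f$ is a $T$-linear map $T^*\to\mathcal O$. It is therefore evaluation at $b_fe$, where $e$ generates $\operatorname{Ann}\mathfrak p\cong\mathcal O$ and $b_f\in\mathcal O$. Since $\operatorname{Ann}\mathfrak p$ is saturated in $T$, the image of $\lambda\gamma_f$ is $(b_f)$. Its value at $\lambda\in T^*$ is $b_f\lambda(e)$.

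Write $f=az$. Comparing the Koszul complexes of $f$ and $z$ shows that this value is also $\lambda(\det a)$, up to a unit. As $f$ varies, these determinants generate the Fitting ideal of $\operatorname{Cot}(T)$. Hence $\operatorname{Fitt}\operatorname{Cot}(T)=\lambda(\mathfrak d_T)\,\eta(T)$. ∎

## 6. The local formula

Return to $A=\mathcal P/I$, and put $h=q-1$. Let $\lambda:A\to\mathcal O$ be the point $(\Phi,N)$ given by a Steinberg representation $\rho$.

Let $\Omega=\Omega_{\mathcal P/\mathcal O}\otimes_\lambda\mathcal O$. It is spanned by the entries of $d\Phi$ and $dN$, subject to $\operatorname{tr}d\Phi=0$. Let $dI\subset\Omega$ be the span of the differentials of elements of $I$. Define $\theta:M_n(E)\to\Omega\otimes E$ by
$$\theta(Z)=\operatorname{tr}(Z\Phi^{-1}d\mu)=\operatorname{tr}\big([N,Z]\Phi^{-1}d\Phi\big)+\operatorname{tr}\big((Z-q\Phi Z\Phi^{-1})dN\big).\tag{6.1}$$

**Lemma 6.1.** The map $\theta$ is injective, and $dI=\theta(\Lambda_\rho)$.

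*Proof.* In an eigenbasis of $\Phi$ over $E$, write $N=\sum t_iE_{i,i+1}$ with all $t_i\neq0$. The solutions of $Z\Phi=q\Phi Z$ are the matrices $Z=\sum g_it_i^{-1}E_{i+1,i}$. For these,
$$[N,Z]=\operatorname{diag}(g_i-g_{i-1}),\qquad g_0=g_n=0.\tag{6.2}$$
So $Z\mapsto[N,Z]$ maps them bijectively onto the traceless elements of $E[\Phi]$.

If $\theta(Z)=0$, then $Z\Phi=q\Phi Z$ and $[N,Z]\in E\Phi$. Taking traces gives $[N,Z]=0$, so $Z=0$.

We now compute the differentials of the generators of $I$. The entries of $\mu$ give $\theta(M_n(\mathcal O))$.

For $b\ge1$, wherever $\Phi$ is invertible there is an identity of functions
$$(1-q^b)\operatorname{tr}(\Phi^aN^b)=\operatorname{tr}\Big(\sum_{i=0}^{b-1}q^iN^{b-1-i}\Phi^{a-1}N^i\,\mu\Big).$$
Hence $d\operatorname{tr}(\Phi^aN^b)=\theta\big(\epsilon\,\Phi^aN^{b-1}/(1-q^b)\big)$, where $\epsilon$ is a sum of $b$ powers of $q$. For $b>n$ this vanishes. For $b\le n$, both $\epsilon$ and $(1-q^b)/h$ are units. So these differentials span $\theta(h^{-1}\mathcal O[\Phi,N])$.

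Finally, by the Cayley–Hamilton theorem and $p>n$, the $d\operatorname{tr}\Phi^a$ span the forms $\operatorname{tr}(f\Phi^{-1}d\Phi)$ with $f\in\mathcal O[\Phi]$. Subtracting an integral multiple of $\Phi$ makes $f$ traceless and does not change the form. By (6.1) and (6.2), we obtain the image under $\theta$ of the third summand of $\Lambda_\rho$. ∎

**Theorem 6.2.** We have $\ell(\mathcal O/\lambda(\mathfrak d_A))=d(\rho)$.

*Proof.* Regard $\mu$ as a sequence of $n^2$ elements of $I$. The injectivity of $\theta$ shows that $\mu$ generates $I$ along $U_E^{\rm reg}$.

Let $f\in I^{n^2}$, and write $f=a\mu$ after localizing at $\ker\lambda$. Then $\lambda\gamma_f=\det\lambda(a)\cdot\lambda\gamma_\mu$, and $\lambda(a)$ expresses $df$ in terms of $d\mu$. By Lemma 6.1, the least possible order of this determinant is $-\ell(\Lambda_\rho/M_n(\mathcal O))$. Thus
$$\operatorname{ord}\lambda(\mathfrak d_A)=\operatorname{ord}\lambda(\gamma_\mu(\omega_A))-\ell(\Lambda_\rho/M_n(\mathcal O)).\tag{6.3}$$

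On $\mathcal Z_{\mathcal O}$, the map $N^{n-1}:L_n\to L_1$ defines a map $\mathcal L\to\mathscr O$. By (4.1), it induces $\beta:\omega_A\to A$. Both $\beta$ and $\gamma_\mu$ are isomorphisms over $U^{\rm reg}_E\cong\mathrm{PGL}_{n,E}$, and every unit on this variety is constant. So $\gamma_\mu=\kappa\beta$ for some $\kappa\in E^\times$ that does not depend on $\lambda$.

The flag $(\ker N^i)_i$ lifts $\lambda$ to an $\mathcal O$-point $\tilde\lambda$ of the zero scheme of $\mu$ in $\mathcal Z_{\mathcal O}$. The map $\lambda\beta$ factors as
$$H^0(\mathcal K\otimes\mathcal L)\to\tilde\lambda^*\mathcal L\xrightarrow{N^{n-1}}\mathcal O.$$
The first arrow is surjective, because $\mathcal L$ is a quotient of the trivial bundle $V^*\otimes V$. So (6.3) becomes
$$\operatorname{ord}\lambda(\mathfrak d_A)=\operatorname{ord}\kappa+\operatorname{ord}(N^{n-1})-\ell(\Lambda_\rho/M_n(\mathcal O)).$$

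To find $\operatorname{ord}\kappa$, evaluate this at $(\Phi_0,\sum E_{i,i+1})$. This point lies in $U^{\rm reg}(\mathcal O)$, where $A$ is smooth, so the left side is zero. By (6.2), the third summand of $\Lambda_\rho$ is integral there. Since $\Phi_0\equiv1\pmod h$, the quotient $\Lambda_\rho/M_n(\mathcal O)$ is free over $\mathcal O/h$ on the elements $h^{-1}N^j$ for $0\le j<n$. Therefore $\operatorname{ord}\kappa=n\operatorname{ord}h$. ∎

**Lemma 6.3.** Let $R^\square$ be the unrestricted lifting ring of $\bar\rho$. At the point $\rho$,
$$\ell(\operatorname{Cot}(R^\square)_{\rm tors})-\ell(\operatorname{Cot}(R^{\rm St})_{\rm tors})=\ell(\Lambda_\rho/M_n(\mathcal O)).$$

*Proof.* Put $\Lambda'=\theta^{-1}(\Omega)$. By Lemma 6.1, $\operatorname{Cot}(R^{\rm St})_{\rm tors}\cong\Lambda'/\Lambda_\rho$.

Since $\operatorname{tr}\Phi$ is a unit, (6.1) shows that $Z\in\Lambda'$ exactly when $[N,Z]$ and $Z-q\Phi Z\Phi^{-1}$ are integral. Thus
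$$\Lambda'/M_n(\mathcal O)=H^0(G_K,\operatorname{ad}\rho(1)\otimes E/\mathcal O).$$
By Tate duality, this finite module is dual to $H^2(G_K,\operatorname{ad}\rho)$.

The Pontryagin dual of $\operatorname{Cot}(R^\square)$ is $Z^1(G_K,\operatorname{ad}\rho\otimes E/\mathcal O)$. Its quotient by its maximal divisible submodule is $H^2(G_K,\operatorname{ad}\rho)$. So $\operatorname{Cot}(R^\square)_{\rm tors}$ has the same length as $\Lambda'/M_n(\mathcal O)$. ∎

### Proof of Proposition B

If a lattice is spanned by $\mathcal O^r$ and the columns of a matrix, its length over $\mathcal O^r$ is minus the least order of a minor of that matrix. Here the empty minor $1$ is included.

(1) Choose a basis with $\Phi=\begin{pmatrix}q&s\\0&1\end{pmatrix}$ and $N=uE_{12}$. Then $(s,u,h)=(\varpi^{n_q})$. Modulo $M_2(\mathcal O)$, the lattice $\Lambda_\rho$ is spanned by the scalar $h^{-1}$ and the traceless matrices
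$$\frac shE_{12},\qquad\frac uhE_{12},\qquad Z=\frac1{uh}\begin{pmatrix}-sh&-s^2\\h^2&sh\end{pmatrix}.$$
Indeed, $Z\Phi=q\Phi Z$ and $[N,Z]=2\Phi-(q+1)$. The minors of these three vectors generate $(uh)^{-1}(s,u,h)^2$. So $\ell(\Lambda_\rho/M_2(\mathcal O))=2\operatorname{ord}h+\operatorname{ord}u-2n_q$, and $d(\rho)=2n_q$.

(2) The lattice $\Lambda_\rho$ is the direct sum of its parts on the diagonals. For $0\le j<n$, the $j$-th superdiagonal contributes $\max(0,t-\operatorname{ord}N^j)$ to the length.

For the subdiagonal, write an element of $\mathcal O[\Phi]$ as $(g(\Phi)-g(q\Phi))/h$, where $g\in\mathcal O[x]$ has degree at most $n$ and $g(1)=0$. This element is traceless exactly when $g(q^n)=0$. In that case (6.2) is solved by $g_i=g(q^{n-i})/h$.

Take the basis $g=(x-q^n)(x-1)^j$ for $1\le j<n$. Up to a unit in each row, the resulting matrix is $(t_i^{-1}w_i^{j-1}h^j)_{i,j}$, where $w_i=(q^{n-i}-1)/h$. The $w_i$ are distinct modulo $\varpi$. By the Vandermonde determinant, the least order of an $r\times r$ minor is $\sum_{j\le r}(jt-m_j)$. So the subdiagonal contributes $\sum_j\max(0,m_j-jt)$. Since $\operatorname{ord}N^{n-1}=\sum m_j$, the formula follows. ∎

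## 7. Proof of Theorem A

We use four known results.

**(a) Local rings.** For $v\in S\setminus Q$, the ring $R_v$ is a reduced, $\mathcal O$-flat complete intersection. Its relative dimension is $n^2$ if $v\nmid p$, and $n^2+[F_v^+:\mathbf Q_p]\,n(n-1)/2$ if $v\mid p$. See [CHT, §2.4] and [Sh2, Theorem 2.5]. By Theorem C, $R^{\rm St}$ also has relative dimension $n^2$.

**(b) Presentation.** There is a power series ring $R_\infty$ over $\widehat\bigotimes_{v\in S}R_v$ and a presentation $R=R_\infty/(y_1,\dots,y_r)$ with $r\le\dim R_\infty-1$. This is the presentation over the local rings and the Euler characteristic computation of [CHT, §§2.2–2.3], with the framing variables included among the $y_i$. It uses the oddness of the polarization and $H^0(F^+,\operatorname{ad}\bar\rho(1))=0$. The latter holds because $\zeta_p\notin F$ and $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible.

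**(c) Finiteness and automorphy.** The ring $R$ is finite over $\mathcal O$, and all its $\overline E$-points are automorphic. If no unrestricted ring occurs, each $R_v$ is a single geometric component containing $\rho_v$; for $v\in Q$ this was shown in §4. The assertion is then Thorne's theorem [BLGGT, Theorems 2.3.1 and 2.3.2].

Otherwise $p\ge2n+2$. Fontaine–Laffaille representations are potentially diagonalizable, so automorphy follows from [BLGGT, Theorem 4.2.1]. Every choice of local components contains an automorphic point by [BLGGT, Theorem 4.4.1]. Theorem 2.3.2 there gives finiteness for each of the finitely many choices.

**(d) Selmer vanishing.** At each such automorphic point, the geometric Bloch–Kato Selmer group of the adjoint representation vanishes [Al]. So the tangent spaces of $R[1/p]$ vanish, and $R[1/p]$ is reduced.

*Proof of (1).* By (a) and Theorem C, $R_\infty$ is Cohen–Macaulay and $\mathcal O$-flat. By (b) and (c), $(\varpi,y_1,\dots,y_r)$ is a system of parameters, hence a regular sequence. So $R$ is $\mathcal O$-flat, and it is reduced by (d). All its $\overline E$-points are automorphic, so $R\to\mathbf T$ is injective.

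*Proof of (2).* By Lemma 5.1,
$$\delta_\lambda(\mathbf T)=\operatorname{ord}\lambda(\mathfrak d_R)=\operatorname{ord}\lambda(\mathfrak d_{R_\infty})=\sum_{v\in S}\operatorname{ord}\lambda(\mathfrak d_{R_v}).$$
The terms with $v\notin Q$ vanish by (a). The others equal $d(\rho_v)$ by Theorems C and 6.2.

*Proof of (3).* Move $Q$ into $\Sigma$. Parts (1) and (2) give $\mathbf T'=R'_\infty/(y_1,\dots,y_r)$ and $\delta_\lambda(\mathbf T')=0$. Imposing the Steinberg conditions gives a presentation of $\mathbf T$ by the same sequence $y$.

The cotangent modules of $R'_\infty$ and $R_\infty$ have rank at least $r$, and they become finite after dividing by the $dy_i$. So both have rank $r$, and the $dy_i$ are linearly independent in both. By the snake lemma, $\operatorname{Cot}(\mathbf T')\to\operatorname{Cot}(\mathbf T)$ has the same kernel as $\operatorname{Cot}(R'_\infty)\to\operatorname{Cot}(R_\infty)$. This is the argument of [BKM1, §7].

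This kernel is finite, so its length is the difference of the lengths of the torsion submodules. Lemma 6.3 gives
$$\ell(\operatorname{Cot}\mathbf T')-\ell(\operatorname{Cot}\mathbf T)=\sum_{v\in Q}\ell(\Lambda_{\rho_v}/M_n(\mathcal O)).$$
Adding $\delta_\lambda(\mathbf T)-\delta_\lambda(\mathbf T')=\sum_{v\in Q}d(\rho_v)$ proves (3). ∎
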